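\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title[Simplicial volume and Euler characteristic]{Simplicial volume and Euler characteristic of nonpositively curved manifolds without 3-flats}
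\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C23; Secondary 53C20, 57R20}

\begin{abstract}
Gromov conjectured that a closed aspherical manifold with nonzero Euler characteristic has positive simplicial volume. We prove this in every dimension for nonpositively curved manifolds whose universal cover contains no three-dimensional flat. The metric need not be analytic, and the flat planes need not be isolated or periodic.
\end{abstract}

\maketitle

\section{Introduction and Results}

Let $M$ be a closed, connected, oriented $n$-manifold. The \emph{Gromov norm} $\norm{\alpha}_1$ of a real homology class $\alpha$ is the infimum of $\sum|a_i|$ over the singular cycles $\sum a_i\sigma_i$ in that class. The \emph{simplicial volume} is $\norm M=\norm{[M]}_1$. It is positive exactly when a nonzero class in $H^n(M,\R)$ has a bounded representative \cite{G82}.

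Connell and Wang \cite{CWnorms} bound the harmonic norm by the Gromov norm on several classes of nonpositively curved manifolds. Any such bound requires the Gromov norm to be positive, and positivity is unresolved even for the fundamental class. There are two conjectures of Gromov about it (see \cite[p.~11]{G82}, \cite[p.~232]{G93} and \cite{CRW}).

\begin{conj}\label{conj:ric}
A closed manifold with nonpositive sectional curvature and negative Ricci curvature has positive simplicial volume.
\end{conj}

\begin{conj}\label{conj:euler}
A closed aspherical manifold with $\chi(M)\neq0$ has positive simplicial volume.
\end{conj}

Connell and Wang \cite[Conjecture 4.1]{CWremarks} expect that negative Ricci curvature at one point is enough. This would imply Conjecture \ref{conj:euler} in nonpositive curvature, since there the Gauss--Bonnet integrand vanishes wherever the Ricci tensor is degenerate.

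Positivity is known for locally symmetric spaces of noncompact type \cite{LS,Bu}, and for aspherical manifolds with hyperbolic or suitably relatively hyperbolic fundamental group \cite{Mi,Fr}. In nonpositive curvature it also holds if $\Ric_{\lfloor n/4\rfloor+1}<0$ at some point, or if no ray from some point carries a nonzero perpendicular parallel Jacobi field \cite{CWremarks}, or if there is an isolated closed totally geodesic hypersurface \cite{CRW}. For recent work on convex projective manifolds, see \cite{BFR,Ta}. The result closest to ours is due to Kim and Wan.

\begin{theorem}[\cite{KW}]\label{thm:KW}
Every closed nonpositively curved $4$-manifold satisfies $\norm M\ge\frac1{11}|\chi(M)|$.
\end{theorem}

Their proof bounds the terms of the Allendoerfer--Weil formula on faces of dimension at most two, which suffices only up to dimension four. We allow any dimension and restrict the flats instead. A \emph{$k$-flat} is an isometrically embedded copy of $\R^k$.

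\begin{theorem}\label{thm:main}
Let $M$ be a closed oriented nonpositively curved manifold whose universal cover contains no $3$-flat. Then the real Euler class of $M$ is bounded. In particular, $\chi(M)\ne0$ implies $\norm M>0$.
\end{theorem}

Excluding $2$-flats would make $\pi_1(M)$ hyperbolic. Under our hypothesis, flat planes may pass through every point, and parallel sets of geodesics may have any dimension. Symmetric spaces of rank two, products of two negatively curved manifolds and nonpositively curved graph $3$-manifolds all satisfy it.

Bangert and Schroeder \cite{BS} showed that if a closed nonpositively curved manifold is real analytic and its universal cover contains a $k$-flat, then its fundamental group contains $\Z^k$. For analytic metrics our hypothesis is therefore algebraic.

\begin{corollary}
Let $M$ be a closed real analytic manifold of nonpositive curvature. If $\chi(M)\neq0$ and $\pi_1(M)$ contains no $\Z^3$, then $\norm M>0$.
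\end{corollary}

Volume and simplicial volume are both multiplicative under covers. So the comparison of \cite{CWnorms} follows in degree zero, with no condition on $k$-Ricci curvature.

\begin{corollary}
Let $M$ be as in Theorem \ref{thm:main}, with $\chi(M)\ne0$. There is a constant $C$ such that $\norm\beta_H\le C\vol(M')^{-1/2}\norm{\beta^*}_1$ for every connected finite cover $M'$ and every $\beta\in H^0(M',\R)$. Here $\norm\cdot_H$ is the harmonic norm and $\beta^*$ is the Poincar\'e dual of $\beta$.
\end{corollary}

\begin{remark}
We do not settle Conjecture \ref{conj:euler} in the presence of $3$-flats, and we say nothing about Conjecture \ref{conj:ric} when $\chi(M)=0$. Our bound on the Euler class depends on $M$, unlike that of Theorem \ref{thm:KW}.
\end{remark}

As in barycentric straightening \cite{BCG,LS}, we fill a simplex with measures and look at the points where the averaged distance function is nearly critical. These points can spread along flats, and we do not bound the volume they occupy. Instead, in Section \ref{sec:vertices} we add boundedly many vertices so that, at every scale, all such points outside boundedly many balls lie on a long axis. Where the axes are nearly parallel, they define a line field and the Euler form can be made zero. In Section \ref{sec:sheets} we show that two transverse axes span an almost flat sheet of quadratic area. In Section \ref{sec:contract} we contract onto that sheet by a map which is almost insensitive to the measure. In Section \ref{sec:cocycle} we use the contraction to make the remaining Euler form decay cubically in the scale, which proves Theorem \ref{thm:main}.

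\subsection*{Dictionary of notations}
The real Euler class vanishes in odd dimensions, the case of surfaces is classical, and Theorem \ref{thm:KW} covers dimension four. We therefore assume $n\ge6$. We write $M=X/\Gamma$ with $X$ simply connected, and fix $o\in X$. Standard facts on CAT(0) spaces, parallel sets and ultralimits can be found in \cite{BH}.

\begin{center}
\begin{tabular}{|c|l|}
\hline
$\Prob(X)$ & finitely supported probability measures, with the $\ell^1$-norm $\norm\cdot$\\ \hline
$\cP$ & the $(n+1)$-skeleton of the full simplex with vertex set $\Gamma$\\ \hline
$P(\ell)$, $P(E)$ & parallel set of a line $\ell$ or of a $2$-flat $E$\\ \hline
$\pi_E$ & nearest point projection to $E$\\ \hline
\end{tabular}
\end{center}

\section{Adding vertices to a simplex}\label{sec:vertices}

\subsection{Axes}
Fix a smooth convex function $\varphi$ on $[0,\infty)$ which is constant near $0$ and satisfies $\varphi(t)=t$ for $t\ge1$. For $p\in X$ and $\mu\in\Prob(X)$ put
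\[
f_p=\varphi(d(p,\cdot)),\qquad u_p=\nabla f_p,\qquad b_\mu=\sum_p\mu(p)f_p,\qquad V_\mu=\nabla b_\mu .
\]
The functions $f_p$ are smooth, convex and $1$-Lipschitz. Their Hessians are bounded by some $\Lambda\ge1$. We have $|V_\mu-V_{\mu'}|\le\norm{\mu-\mu'}$. At infinity, $V_\mu$ approaches the outward radial unit field, uniformly over the measures supported in a given finite set.

The function $b_\mu-\mu(q)f_q$ is convex. Hence, along a unit speed segment $[y,z]$, the derivative of $f_q$ increases by at most
\begin{equation}\label{eq:affine}
\bigl(|V_\mu(y)|+|V_\mu(z)|\bigr)/\mu(q).
\end{equation}

\begin{defn}
Let $0<\delta<\frac12$ and $R\ge1$. A \emph{$\delta$-axis of size $R$ at $x$ for $\mu$} is a triple $\sigma=(q,y_-,y_+)$ of points of $X$, with $\mu(q)>0$, such that
\begin{itemize}
\item[(A1)] $d(x,y_\pm)\ge R$;
\item[(A2)] $|u_{y_-}(x)-u_q(x)|\le\delta$ and $|u_{y_+}(x)+u_q(x)|\le\delta$;
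\item[(A3)] $|V_\mu|\le\delta\mu(q)$ at each of $x,y_-,y_+$.
\end{itemize}
It has \emph{margin} $\eta$ if $|V_\mu|+\eta\le\delta\mu(q)$ at these three points.
\end{defn}

Replacing $\mu$ by $\mu'$ reduces the margin by at most $2\norm{\mu-\mu'}$.

\subsection{Forcing axes to exist}
Since $\Gamma$ is torsion free, it acts freely on $\cP$. The next proposition makes no assumption on flats.

\begin{prop}\label{prop:vertices}
For each $\delta\in(0,\frac12)$ there are $m\in\mathbb N$, $\eps\in(0,\delta/2]$, an iterated barycentric subdivision $\cP'$ of $\cP$, and an equivariant map $\Phi:\cP\to\Prob(X)$ with the following properties.
\begin{enumerate}
\item On each simplex of $\cP'$, the map $\Phi$ is affine and varies by at most $\eps$.
\item Let $a\in\cP$ and $R\ge1$. Among any $m+1$ points at mutual distance at least $2R$ at which $|V_{\Phi(a)}|\le3\eps$, one has a $\delta$-axis for $\Phi(a)$ of size $R$ and margin $3\eps$.
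\end{enumerate}
\end{prop}

\begin{proof}
Put $s=\delta^2/16$. Choose $m$ so that any $m$ unit vectors in $\R^n$ include three whose mutual inner products are at least $1-s$. Set
\[
c=\frac1{2(n+2)(m+1)},\qquad \eta_l=(cs/100)^l,\qquad \eps=\eta_{m+1}.
\]
Call a set of $m+1$ points \emph{$l$-exceptional for $\mu$, with radius $R\ge1$}, if its points are at mutual distance at least $2R$, satisfy $|V_\mu|\le5\eta_l$, and have no $\delta$-axis for $\mu$ of size $R$ and margin $9\eta_l$.

Let $\cP_0=\cP$, and let $\Phi_0$ be the affine map sending $\gamma\in\Gamma$ to the Dirac mass at $\gamma o$. For $l=1,\dots,m$, subdivide $\cP_{l-1}$ barycentrically until $\Phi_{l-1}$ varies by at most $\eta_l$ on each simplex, and call the result $\cP_l$. For each vertex $v$ of $\cP_l$, let $\mu_v$ be the uniform measure on an $l$-exceptional set for $\Phi_{l-1}(v)$, chosen equivariantly. If there is no such set, let $\mu_v=\Phi_{l-1}(v)$. Define
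\[
\Phi_l=(1-\eta_l)\Phi_{l-1}+\eta_l\sum_v t_v\mu_v,
\]
where the $t_v$ are the barycentric coordinates of $\cP_l$. Put $\Phi=\Phi_m$, and subdivide further to obtain (a).

Suppose (b) fails for $\mu=\Phi(a)$, and let $x$ be a point of the offending set. For each $l$ choose a vertex $v_l$ of $\cP_l$ with $t_{v_l}(a)\ge1/(n+2)$, and put $\mu_l=\Phi_{l-1}(v_l)$. Then $\norm{\mu-\mu_l}\le4\eta_l$, so the offending set is $l$-exceptional for $\mu_l$. Hence an exceptional set $Q_l$, with some radius $R_l$, was chosen at $v_l$. Its points satisfy
\[
\mu(q)\ge c\eta_l,\qquad |V_\mu(q)|\le9\eta_l\qquad(q\in Q_l).
\]

An open ball of radius $R_l$ contains at most one point of $Q_l$. So we can choose successively $q_l\in Q_l$ at distance at least $R_l$ from $x,q_1,\dots,q_{l-1}$. There are then $i<j<l$ such that the unit vectors $u_{q_i}(x),u_{q_j}(x),u_{q_l}(x)$ have mutual inner products at least $1-s$.

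Consider the segment from $q_l$ to $x$. Its initial velocity is $e=-u_x(q_l)$ and its final velocity is $u_{q_l}(x)$. The derivatives of $f_{q_i}$ and $f_{q_j}$ along it are at least $1-s$ at the end. By \eqref{eq:affine} they increase by at most $10\eta_l/c\eta_j\le s$. Thus $u_{q_i}(q_l)$ and $u_{q_j}(q_l)$ are both within $2\sqrt s=\delta/2$ of $e$.

So $(q_i,q_j,x)$ satisfies (A1) and (A2) at $q_l$, with size $R_l$. Moreover $|V_{\mu_l}|\le13\eta_j$ at $q_l$, $q_j$ and $x$, while
\[
\delta\mu_l(q_i)\ge\delta c\eta_i/2\ge22\eta_j .
\]
The triple is therefore a $\delta$-axis at $q_l$ for $\mu_l$, of size $R_l$ and margin $9\eta_l$. This contradicts the choice of $Q_l$.
\end{proof}

\section{Producing sheets from transverse axes}\label{sec:sheets}

\subsection{Limits of axes}
To an axis $\sigma=(q,y_-,y_+)$ at $x$ we attach
\[
g_\sigma=f_{y_-}+f_{y_+},\qquad h_\sigma=f_{y_-},\qquad w_\sigma=\nabla h_\sigma .
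\]
Note that $|\nabla g_\sigma(x)|\le2\delta$. Two axes at $x$ are \emph{transverse} if the angle $\alpha$ between their vectors $w_\sigma(x)$ satisfies $\sin^2\alpha\ge\frac1{20}$.

Consider a sequence of $\delta$-axes $\sigma$ of size $R$ at $x$ for $\mu$, together with numbers $r\ge1$, such that $\delta\to0$ and $r/R\to0$. We suppress the index of the sequence. Let $X_\infty$ be an ultralimit of $(X,d/r,x)$, which is a complete CAT(0) space. For uniformly Lipschitz functions $f$, write $\bar f$ for the limit of $(f-f(x))/r$. If $r=1$, then $X_\infty=X$ after translation by elements of $\Gamma$.

The proof of (b) below is in the spirit of the splitting results for affine functions in \cite{LyS}.

\begin{lemma}\label{lem:limit}
In this situation the following hold.
\begin{enumerate}
\item The segments $[x,y_\pm]$ converge to the two halves of a line $\ell$. On $P(\ell)=\R\times Y$, the function $\bar g_\sigma$ vanishes and $\bar h_\sigma$ is the $\R$-coordinate.
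\item If $|V_\mu(y)|\le\delta\mu(q)$ and $d(x,y)/r\to\infty$, then the limit of $[x,y]$ lies in $P(\ell)$.
\item Let $\sigma'$ be a second such sequence at the same points for the same measures, with limit $\ell'$. Then $\ell$ and $\ell'$ coincide or span a flat plane. Their angle is the limit of the angles between $w_\sigma(x)$ and $w_{\sigma'}(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The angle between the two segments tends to $\pi$, so by comparison the limit is a line. We have $\bar f_{y_-}(\ell(t))=t$ for $t\le0$ and $\bar f_{y_+}(\ell(t))=-t$ for $t\ge0$. Both functions are $1$-Lipschitz, and their sum is nonnegative because $\nabla g_\sigma(x)\to0$. So both formulas hold for all $t$. A $1$-Lipschitz function equal to $t$ on $\ell$ equals the $\R$-coordinate on $\R\times Y$, and (a) follows.

(b) On the segments from $x$ to $y_-$, $y_+$ and $y$, the derivative of $b_\mu$ is at most $\delta\mu(q)$. On all of $X$ we have $b_\mu\ge b_\mu(x)-\delta\mu(q)d(x,\cdot)$. Hence
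\[
|b_\mu-b_\mu(x)|\le\delta\mu(q)\,tr
\]
on the convex hull of the initial parts of length $tr$ of the three segments. Along any segment in this hull, $f_q$ therefore differs from its linear interpolation by at most $2\delta tr$. So $\bar f_q$ is affine on every segment joining two points of the limit rays. By (A2), $\bar f_q(\ell(t))=t$.

Let $z$ lie on the third limit ray. As $t\to\pm\infty$, the segments $[z,\ell(t)]$ converge to two rays on which $\bar f_q$ has slopes $\pm1$. Since $\bar f_q$ is $1$-Lipschitz, these rays form a line. It is parallel to $\ell$.

(c) By symmetry we may assume $\mu(q')\le\mu(q)$. Then (b) gives $\ell'\subset P(\ell)$, which proves the first assertion. By comparison, the angle between two limit rays is at least the limit of the corresponding angles. Applying this to a supplementary pair gives equality.
\end{proof}

\subsection{Sheets}
From now on $X$ has no $3$-flat, and \emph{flat} means $2$-flat. Two parallel flats bound a flat slab, so by cocompactness the distance between them is uniformly bounded. This is our only use of the hypothesis. Fix $B\ge3$ such that parallel flats are at distance at most $B-2$, and every point of $X$ is within $B$ of $\Gamma o$.

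Two subsets of $X$ are \emph{$D$-close on $U$} if every point of either one that lies in $U$ is within $D$ of the other. Let $T\ge10^4B$ be a constant, to be fixed in Section \ref{sec:cocycle}.

\begin{defn}\label{def:sheet}
A closed set $S\subset X$ is a \emph{sheet on $U$} if, for each $z\in S\cap U$, some flat $E$ with $d(z,E)\le1/T$ is $B$-close to $S$ on $B(z,T)$.
\end{defn}

We shall use an elementary fact twice. Suppose that differentiable convex functions $k_j$ on $[0,r]$ satisfy $\sum k_j'(0)\ge-\eta$ and $\sum(k_j(r)-k_j(0))\le\eta r$. Then for each $j$,
\begin{equation}\label{eq:slopes}
0\le\frac{k_j(r)-k_j(0)}r-k_j'(0)\le2\eta .
\end{equation}

\begin{lemma}\label{lem:sheet}
Given $T$, there is $\theta>0$ such that the following holds for all sufficiently small $\delta$. Let $1/\delta\le r\le\delta R$. Let $\sigma_1,\dots,\sigma_4$ be $\delta$-axes of size $R$ at $x$ for $\mu$, with $\sigma_1,\sigma_2$ transverse. Write $g_j,h_j,w_j$ for the associated objects, and put
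\[
S=\{|\nabla g_1|\le\theta,\ |\nabla g_2|\le\theta\},\qquad S'=\{|\nabla g_j|\le\theta\text{ for }j=1,\dots,4\}.
\]
Then $x\in S'$. For each $z\in S\cap B(x,r)$, there is a flat $E$ with $d(z,E)\le1/T$ which is $B$-close on $B(z,T)$ to both $S$ and $S'$. For $z=x$ we may also require that each $w_j(x)$ be within $1/T$ of $TE$ in $TX$.
\end{lemma}

\begin{proof}
We have $x\in S'$ once $2\delta\le\theta$. Put $h=(h_1,h_2)$.

\emph{Step 1. For fixed $\theta$ and small $\delta$, the set $h(S')$ contains $h(x)+[-2r,2r]^2$.}

Take a sequence of counterexamples with $\delta\to0$, and pass to $X_\infty$ at scale $r$. By Lemma \ref{lem:limit}, the lines $\ell_1,\ell_2$ span a plane $E_\infty$, and this plane lies in every $P(\ell_j)$. So every $\bar g_j$ vanishes on $E_\infty$, and $\bar h$ is linear there. By transversality, $\bar h$ maps the parallelogram with vertices $\ell_1(\pm300),\ell_2(\pm300)$ onto a set containing $[-3,3]^2$.

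Cone the corresponding geodesic quadrilateral in $X$ to $x$. This gives a parametrized disc $D$ which converges to the parallelogram.

Let $H=\sum g_j$. For $y\in D$ let $z(y)$ be the minimum point of $H+d(y,\cdot)^2/2r$. It depends continuously on $y$, and $|\nabla H(z(y))|=d(y,z(y))/r$. We have $H(y)\le H(x)+o(r)$ and $H\ge H(x)-8\delta\,d(x,\cdot)$. Comparing the values at $y$ and $z(y)$ gives $d(y,z(y))=o(r)$, and hence $\nabla H(z(y))\to0$. These estimates are uniform in $y$, because they hold along every sequence of points of the discs.

Fix $j$ and write $z=z(y)$. The limit of $z$ lies in $E_\infty$, and so on a line parallel to $\ell_j$. Each $\bar g_i$ is convex and bounded on that line, hence constant. Choose points $z'$ converging to the point at distance $1$ further along the line. Then $H(z')-H(z)=o(r)$, and the two summands of $g_j$ have average slopes $\pm1+o(1)$ on $[z,z']$. Apply \eqref{eq:slopes} to the eight summands of $H$. It shows that the initial slopes of these two summands are also $\pm1+o(1)$. Therefore $\nabla g_j(z)\to0$.

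Thus $z(D)\subset S'$. On $D$, the map $(h\circ z-h(x))/r$ is uniformly close to the linear map above. By degree it covers $[-2,2]^2$, a contradiction.

\emph{Step 2.} Suppose the lemma fails for some $T$. Take counterexamples with $\theta\to0$, and with $\delta\to0$ so fast that Step 1 applies. Let $z\in S\cap B(x,r)$ be the offending points, and let $\alpha$ be the limiting angle between $w_1(x)$ and $w_2(x)$.

First rescale by $r$. Since $\nabla g_1(z)\to0$, the segments from $z$ to the two ends $y_\pm$ of $\sigma_1$ converge to a line parallel to $\ell_1$. On this line the convex functions $\bar g_2$ and $\bar h_2$ differ by bounded amounts from their restrictions to $\ell_1$. So $\bar g_2$ is constant on it, and $\bar h_2$ is affine with slope $\cos\alpha$. By convexity,
\begin{equation}\label{eq:commute}
g_2\le g_2(z)+o(1)\,d(z,\cdot)
\end{equation}
on the initial parts of length $r$ of the two segments. By \eqref{eq:slopes}, $\langle w_1(z),w_2(z)\rangle\to\cos\alpha$.

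Now translate by $\Gamma$ so that $z$ converges in $X$, without rescaling. After passing to a subsequence, the ends of $\sigma_1,\sigma_2$ converge to the ends of two lines $c_1,c_2$ through the limit point, which meet at angle $\alpha$. The function $g_j-g_j(z)$ converges locally in $C^1$ to the sum of the two Busemann functions of $c_j$. This sum is nonnegative, and both its zero set and its critical set equal $P(c_j)$. By \eqref{eq:commute}, $c_1\subset P(c_2)$. So the two lines span a flat $E$, and
\[
P(c_1)\cap P(c_2)=P(E)=E\times Y,\qquad \operatorname{diam}Y\le B-2 .
\]
On this set, the limit of $h-h(z)$ is the projection to $E$ followed by a linear isomorphism onto $\R^2$.

Points of $S\cap B(z,T)$ can accumulate only in $P(E)$. They are therefore eventually within $B$ of $E$.

Conversely, let $e\in E$ with $d(e,z)\le T$. By Step 1 there is $e'\in S'$ with $h(e')=h(e)$. On $[z,e']$ the derivatives of $g_1,g_2$ are at most $\theta$ in absolute value, and so those of $h_1,h_2$ vary by at most $2\theta$. Every limit of these segments thus lies in $P(E)$. If their lengths were unbounded, we would obtain a ray in $P(E)$ on which the limit of $h-h(z)$ is constant. This is impossible because $Y$ is bounded. So $e'$ accumulates only in the fiber of $E\times Y$ over the limit of $e$, and eventually $d(e,e')\le B$. Since $S'\subset S$, both sets are $B$-close to $E$ on $B(z,T)$.

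Finally suppose $z=x$. Lemma \ref{lem:limit}(c), applied without rescaling, puts the limit lines of $\sigma_3,\sigma_4$ in $E\times Y$. They meet $E$ and $Y$ is bounded, so they lie in $E$. All the conclusions thus hold eventually, a contradiction.
\end{proof}

The next lemma will give the quadratic volume bound.

\begin{lemma}\label{lem:count}
The following holds for all sufficiently small $\delta$. Let $\sigma_1,\sigma_2$ be transverse $\delta$-axes of size $1/\delta$ at $x$ for $\mu$, with first entries $q_1,q_2$. If $|V_\mu(x')|\le\delta\min_j\mu(q_j)$ and $d(x,x')\ge1/\delta$, then
\[
d(x,x')\le10\max_j|f_{q_j}(x')-f_{q_j}(x)| .
\]
\end{lemma}

\begin{proof}
Let $\delta\to0$ and apply Lemma \ref{lem:limit} with $r=1$. The lines $\ell_1,\ell_2$ span a flat $E$. The limit ray of $[x,x']$ lies in $P(\ell_1)\cap P(\ell_2)=E\times Y$, and hence in $E$. By transversality, its direction has inner product at least $0.11$ in absolute value with one of the limits of $u_{q_j}(x)$. By \eqref{eq:affine}, the derivative of $f_{q_j}$ varies by at most $2\delta$ on all of $[x,x']$. The inequality follows.
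\end{proof}

\section{Contracting onto a sheet}\label{sec:contract}

\subsection{Slowly varying weights on flats}
Two flats at finite Hausdorff distance are parallel. By compactness we obtain the following statement.

\begin{itemize}
\item[$(*)$] Consider pairs of flats which meet $B(z,100B)$ and are $100B$-close on $B(z,T/10)$. As $T\to\infty$, every limit of such pairs modulo $\Gamma$ is a parallel pair. In particular, for large $T$ the two flats are $(B-1)$-close on $B(z,200B)$.
\end{itemize}

For each $z\in\Gamma o$ choose, equivariantly, a finite set $\mathcal E_z$ of flats such that every flat meeting $B(z,51B)$ is $B$-close on $B(z,T)$ to a member of $\mathcal E_z$.

The next proof adapts to sheets the halving argument which gives exponential divergence in hyperbolic spaces. The principle that flats of top dimension behave like hyperbolic geodesics is developed in \cite{KL}. The use of almost constant weights is modeled on \cite{Mi}.

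\begin{lemma}\label{lem:weights}
For large $T$ there are $k_0$ and $C$ as follows. To each integer $k\ge k_0$, each $z\in\Gamma o$ and each sheet $S$ on $B(z,2^k)$ with $d(z,S)\le50B$, one can assign equivariantly a probability measure $\nu_z^k(S)$ on $\mathcal E_z$ such that
\begin{enumerate}
\item every flat of positive weight is $4B$-close to $S$ on $B(z,T/3)$;
\item if two such sheets $S,S'$ are $2B$-close on $B(z,2^k)$, then $\norm{\nu^k_z(S)-\nu^k_z(S')}\le C2^{-k^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose two sheets $S,S'$ on $B(z,r)$ are $4B$-close there. We claim that they are $2B$-close on $B(z,r-T)$. Take $p\in S$ in the smaller ball and $p'\in S'$ within $4B$ of it. Let $E,E'$ be their flats from Definition \ref{def:sheet}. These are $6B$-close on $B(p,T/2)$. By $(*)$,
\[
d(p,S')\le1/T+(B-1)+B\le2B,
\]
which proves the claim.

Form a graph whose vertices are the sheets on $B(z,2^k)$, two of them being adjacent if they are $2B$-close on that ball. By the claim and induction on $j$, vertices at graph distance at most $2^j$ are $2B$-close on $B(z,2^k-2jT)$. Choose $k_0$ so that $2^k-2k^2T\ge T$ for $k\ge k_0$.

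For $E\in\mathcal E_z$, let $\mathcal A_E$ be the set of vertices which are $2B$-close to $E$ on $B(z,T/2)$. Let $\nu^k_z(S)$ give $E$ a weight proportional to
\[
\max\{0,\ 1-2^{-k^2}\operatorname{dist}(S,\mathcal A_E)\},
\]
where the distance is taken in the graph. If $d(z,S)\le50B$, one of these numbers equals $1$. Now (a) follows from the previous paragraph, and (b) from the finiteness of $\mathcal E_z$.
\end{proof}

We put $\nu^k_z(S)=0$ when $d(z,S)>50B$.

\subsection{The contraction}
Let $S$ be a sheet on $B(x,r)$, with $x\in S$ and $r\ge4T$. A \emph{weight system} $\nu$ for $S$ assigns to each $z\in\Gamma o\cap B(x,r/2)$ a measure $\nu_z$ on $\mathcal E_z$ such that
\begin{itemize}
\item $\nu_z$ has mass at most $1$, with equality if $d(z,S)\le48B$;
\item every flat of positive weight is $6B$-close to $S$ on $B(z,T/4)$.
\end{itemize}
Fix a smooth function $\beta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,20B]$ and to $0$ on $[21B,\infty)$. For $y\in B(x,r/4)$ with $d(y,S)<10B$, define a measure on flats by
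\[
m_y(E)=\sum_{z\in\Gamma o\cap B(y,T/10)}\nu_z(E)\,\beta\bigl(d(z,\pi_Ey)\bigr).
\]
Every flat with $\nu_z(E)>0$ in this sum is $6B$-close to $S$ on $B(y,T/7)$, so $d(y,E)\le16B$. It follows that only points $z$ with $d(z,y)\le37B$ contribute, and these satisfy $d(z,S)\le47B$. A point $z$ with $d(z,y)\le B$ contributes mass $1$. Thus $m_y$ has mass at least $1$ and depends smoothly on $(y,\nu)$.

Let $\rho_\nu(y)$ be the center of mass of the points $\pi_Ey$ with weights $m_y(E)$. Let $p_E(y)$ be the orthogonal projection of $T_yX$ onto $(\ker d\pi_E)^\perp$. Let $\Pi_\nu(y)$ be the plane spanned by the top two eigenvectors of the $m_y$-average of the $p_E(y)$, wherever the second and third eigenvalues are distinct.

\begin{prop}\label{prop:contract}
There is $L\ge2$, depending only on $M$, such that for each $\eps_0>0$ the following holds when $T$ is large. The iterates $x_i=\rho_\nu^i(x)$ define a broken geodesic $x_t$, $0\le t\le r/100B$, of speed at most $16B$, and:
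\begin{enumerate}
\item along this path $\rho_\nu$ and $\Pi_\nu$ are smooth in $(y,\nu)$, with first derivatives bounded in terms of $M$ and $T$;
\item at each $x_i$, the differential $d\rho_\nu$ has norm at most $L$ and third singular value at most $L\eps_0^3$;
\item $\Pi_\nu(x)$ is within $\eps_0$ of a tangent plane of any flat satisfying Definition \ref{def:sheet} at $x$.
\end{enumerate}
\end{prop}

\begin{proof}
The center of mass lies in the closed convex hull, so $d(y,\rho_\nu y)\le16B$. By $(*)$, the flats charged by $m_y$ are mutually $(B-1)$-close near $y$. Hence $\rho_\nu y$ is within $B$ of each of them, and within $7B$ of $S$. So the iterates are defined.

Statement $(*)$ also applies to the flats charged at neighboring iterates, and to the flat of Definition \ref{def:sheet} at $x$. Therefore $x_i$ is within $B$ of each flat charged by $m_{x_i}$. By convexity, the whole path stays within $7B$ of $S$.

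Let $T\to\infty$, and take a limit modulo $\Gamma$ around a point $y$ of the path. By $(*)$, the flats charged at $y$ and at the nearby iterates converge to mutually parallel flats. Let $P=\R^2\times Y$ be their parallel set. If $x$ is one of the nearby iterates, its limit lies in $P$ by Definition \ref{def:sheet}. The limits of the other nearby iterates lie in $P$ because $P$ is convex. So the limit of $y$ lies in $P$ too.

At a point of $P$, the differential of the projection to any of the limit flats is isometric on the $\R^2$ factor. It has norm at most $1$ and rank two, so it kills the orthogonal complement of that factor. Hence for large $T$ all the $p_E(y)$ are as close as we wish to one projection of rank two. This gives (a) and (c). It also gives
\begin{equation}\label{eq:normal}
|d\pi_E(v)|\le\eps_0^3|v|\qquad\text{for }v\perp\Pi_\nu(y).
\end{equation}

The center of mass is $1$-Lipschitz for the $L^1$-Wasserstein distance \cite[Theorem 6.3]{St}. Both the points $\pi_Ey$ and their weights depend on $y$ only through the maps $\pi_E$. The number of contributing $z$ and the diameter of the set of points are bounded independently of $T$. Hence $|d\rho_\nu(v)|\le L\max_E|d\pi_E(v)|$, with $L$ depending only on $M$. Together with \eqref{eq:normal}, this proves (b).
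\end{proof}

\section{Producing a bounded Euler cocycle}\label{sec:cocycle}

We now prove Theorem \ref{thm:main}. The constants are chosen in the following order. First choose $\eps_0\le10^{-4}$ with
\begin{equation}\label{eq:eps0}
(4L)^{n-1}L\eps_0\le\tfrac18 .
\end{equation}
Next choose $T$ large enough for Section \ref{sec:contract}. Then choose $\theta$ and $\delta<\frac1{10}$ for Lemmas \ref{lem:sheet} and \ref{lem:count}. Finally apply Proposition \ref{prop:vertices} with $\delta/2$ in place of $\delta$, to obtain $m,\eps,\cP'$ and $\Phi$.

Each simplex of $\cP'$ carries the standard metric. The letter $C$ denotes constants depending only on $M$ and these choices. Put
\[
V(x,a)=V_{\Phi(a)}(x),\qquad \mathcal Z=\{(x,a)\in X\times\cP:\ |V(x,a)|<\eps\}.
\]
For each simplex $\Delta$ of $\cP'$, the map $V:X\times\Delta\to TX$ is $C$-Lipschitz and $\mathcal Z\cap(X\times\Delta)$ is relatively compact.

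\subsection{A family of Euler cocycles}
Let $\mathcal B\to M$ be the compact bundle of positive semidefinite symmetric endomorphisms of $TM$ with trace one. Let $\tilde{\mathcal B}\to X$ be its lift, and let $\lambda$ denote the largest eigenvalue. Over $\{\lambda>\frac12\}$ the top eigenline is a line subbundle of the pullback of $TM$. So the real Euler class vanishes there, as one sees on a double cover. Cutting off a primitive, we obtain a smooth closed $n$-form $\hat e$ on $\mathcal B$ which represents the Euler class and vanishes on $\{\lambda\ge\frac34\}$.

Let $\tau$ be a Thom form of $TM$ supported in $\{|v|\le\eps/2\}$. For an equivariant locally Lipschitz map $F:\mathcal Z\to\tilde{\mathcal B}$ and an oriented $n$-simplex $\Delta$ of $\cP$, set
\begin{equation}\label{eq:cocycle}
c_F(\Delta)=\int_{X\times\Delta}F^*\hat e\wedge V^*\tau .
\end{equation}
The integrand has compact support in $\mathcal Z$. By Stokes' theorem, $c_F$ is a $\Gamma$-invariant cocycle. Its class in $H^n(\Gamma,\R)=H^n(M,\R)$ is unchanged by equivariant locally Lipschitz homotopies of $F$.

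Let $F_*(x,a)=(x,I/n)$. Then $F_*^*\hat e$ is the pullback of an Euler form of $M$. The field $V(\cdot,a)$ points outward at infinity, so $V^*\tau$ has integral one over each $X\times\{a\}$. It is thus a Thom form for the bundle $(X\times\cP)/\Gamma\to\cP/\Gamma$, whose fibers are contractible. Hence $c_{F_*}$ represents the Euler class, up to sign.

Every simplex of $\cP$ contains boundedly many simplices of $\cP'$. So it suffices to find a map $F$ homotopic to $F_*$ with
\begin{equation}\label{eq:goal}
\int_{\mathcal Z\cap(X\times\Delta)}|F^*\hat e|\le C\qquad\text{for every $n$-simplex $\Delta$ of $\cP'$.}
\end{equation}

\subsection{Averaging the longest axes}
Take a locally finite, $\Gamma$-invariant smooth partition of unity $\{\phi_y\}$ on $X$, indexed by a net of points $y$, with $\phi_y$ supported in $B(y,\eps/\Lambda)$. An \emph{index} is a pair $j=(y,v)$, where $y$ is in the net, $v$ is a vertex of $\cP'$, and $|V(y,v)|\le3\eps$. The functions $\phi_j(x,a)=\phi_y(x)t_v(a)$ form a partition of unity on $\mathcal Z$. At most $J$ of them are nonzero at any point, for some constant $J$.

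Let $R_j$ be the largest integer which is the size of a $\delta/2$-axis at $y$ for $\Phi(v)$ with margin $3\eps$. It is finite by (A3). Put $R_j=1$ if there is no such axis. When $R_j\ge2$, choose equivariantly such an axis $\sigma_j$ of size $R_j$, write $g_j,w_j$ for the associated objects, and put $\Theta_j=w_j\otimes w_j$. When $R_j=1$, put $\Theta_j=I/n$.

If $R_j\geq2$ and $\phi_j(x,a)>0$, the margin ensures that $\sigma_j$ is a $\delta$-axis of size $R_j-1$ at $x$ for $\Phi(a)$.

Let $\psi_j$ be the partition of unity proportional to $\max\{0,\phi_j-\frac1{2J}\}$. Call $j$ \emph{active} where $\psi_j>0$. On $\mathcal Z$ define
\[
\Theta=\sum_j\psi_j\Theta_j,\qquad R=\Bigl(\sum_j\phi_j/R_j\Bigr)^{-1}.
\]
The map $F_0=(x,\Theta)$ is $C$-Lipschitz and linearly homotopic to $F_*$. We have $|d\log R|\le CR$, and $R_j\ge R/2J$ for every active $j$. For a large constant $R_*$ put
\[
\mathcal W=\{\lambda(\Theta)<0.9,\ R>R_*\}\subset\mathcal Z .
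\]

On $\mathcal W$, every active index gives a $\delta$-axis of size $R/4J$. Let $\alpha_{ij}$ be the angle between $w_i$ and $w_j$. Then
\[
\sum_{i,j}\psi_i\psi_j\sin^2\alpha_{ij}=1-\tr\Theta^2\ge1-\lambda(\Theta)>\tfrac1{10}.
\]
So the functions $\psi_i\psi_j\max\{0,\sin^2\alpha_{ij}-\frac1{20}\}$ have sum at least $\frac1{20}$. Normalizing them gives a $C$-Lipschitz partition of unity $\omega_{ij}$ on $\mathcal W$. Wherever $\omega_{ij}>0$, the indices $i,j$ are active and the axes $\sigma_i,\sigma_j$ are transverse.

\begin{lemma}\label{lem:volume}
Let $\Delta$ be an $n$-simplex of $\cP'$, and let $s\ge1$. The projection to $X$ of $\{R\le s\}\cap(X\times\Delta)$ is covered by $(n+1)m$ balls of radius $5s$. The set $\mathcal W\cap\{R\le s\}\cap(X\times\Delta)$ has volume at most $Cs^2$.
\end{lemma}

\begin{proof}
If $R(x,a)\le s$, then some $j=(y,v)$ has $\phi_j(x,a)>0$ and $R_j\le s$. Here $d(x,y)\le1$ and $v$ is a vertex of $\Delta$. By Proposition \ref{prop:vertices}(b), for each $v$ these points $y$ lie in $m$ balls of radius $2(s+1)$. This proves the first assertion.

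To each point $(x,a)$ of the second set, attach the first entries $(q,q')$ of a transverse pair of active axes. Each of $q,q'$ has weight at least $6\eps/\delta$ for $\Phi(v)$ at some vertex $v$ of $\Delta$. So only boundedly many pairs occur.

Suppose $(x,a)$ and $(x',a')$ have the same pair. Then $|V(x',a)|\le2\eps$, while $\delta\Phi(a)(q)$ and $\delta\Phi(a)(q')$ are at least $5\eps$. By Lemma \ref{lem:count}, the map $(f_q,f_{q'})$ sends a $1/\delta$-separated set of such points $x$ to a $1$-separated subset of $\R^2$. Since the map is Lipschitz, such a set has at most $Cs^2$ points in each of the balls.
\end{proof}

\subsection{Deforming along the sheets}
On $\mathcal W$ put
\[
r=\frac{\delta R}{4J},\qquad \kappa=\log_2(r/4),\qquad k=\lfloor\kappa\rfloor .
\]
We take $R_*$ so large that $r\ge\max\{1/\delta,4T\}$ and $k_0\le k\le\kappa\le r/100B$ on $\mathcal W$.

Let $S_{ij}=\{|\nabla g_i|\le\theta,\ |\nabla g_j|\le\theta\}$. This set depends only on the two indices. Fix $\xi=(x,a)\in\mathcal W$. By Lemma \ref{lem:sheet}, the sets $S_{ij}$ with $\omega_{ij}(\xi)>0$ contain $x$ and are sheets on $B(x,r)$. Any two of them are $2B$-close there, because both contain the set $S'$ of that lemma. For $z\in\Gamma o\cap B(x,r/2)$ define
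\[
\nu_z(\xi)=\sum_{i,j}\omega_{ij}(\xi)\Bigl((k+1-\kappa)\,\nu_z^k(S_{ij})+(\kappa-k)\,\nu_z^{k+1}(S_{ij})\Bigr).
\]
By Lemma \ref{lem:weights}(a), this is a weight system for each of these sheets.

The weights that enter $\rho_\nu$ and $\Pi_\nu$ are locally Lipschitz in $\xi$. Let $\dot\nu$ denote their derivative along a unit vector $\dot\xi=(\dot x,\dot a)$. Since $\sum d\omega_{ij}=0$, Lemma \ref{lem:weights}(b) gives, almost everywhere,
\begin{equation}\label{eq:nudot}
|\dot\nu|\le C2^\kappa\ \text{ in general},\qquad |\dot\nu|\le C2^{-k^2}\ \text{ if }d\kappa(\dot\xi)=0 .
\end{equation}

Proposition \ref{prop:contract} provides a path of bounded speed
\[
\gamma_t(\xi)=(x_t,\Pi_\nu(x_t))\in\Gr_2(TX),\qquad0\le t\le\kappa .
\]
For fixed $t$, the chain rule gives
\begin{equation}\label{eq:chain}
|d\gamma_t(\dot\xi)|\le C\bigl(|d\rho_\nu^{\lfloor t\rfloor}(\dot x)|+L^t|\dot\nu|\bigr).
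\end{equation}

Let $\mathcal D\to\Gr_2(TX)$ be the bundle of positive semidefinite symmetric endomorphisms of trace one of the tautological plane. Its fibers are $2$-discs. Its natural connection has bounded curvature and preserves eigenvalues. Extension by zero maps $\mathcal D$ to $\tilde{\mathcal B}$.

By Lemma \ref{lem:sheet} and Proposition \ref{prop:contract}(c), each active $w_j(x)$ is within $10^{-3}$ of $\Pi_\nu(x)$. Let $p$ be the orthogonal projection onto that plane. Then $\Theta'=p\Theta p/\tr(p\Theta p)$ is within $0.01$ of $\Theta$.

We now define a homotopy on $\mathcal W$. For $-1\le t\le0$, move $\Theta$ linearly to $\Theta'$. For $0\le t\le\kappa$, transport $\Theta'$ along $\gamma_t$ in $\mathcal D$. Throughout, $\lambda$ changes by at most $0.01$.

Let $\zeta$ be a Lipschitz function of $(\lambda(\Theta),R)$ with values in $[0,1]$. Choose it equal to $1$ on $\{\lambda(\Theta)\le0.8,\ R\ge3R_*\}$, and equal to $0$ outside $\{\lambda(\Theta)\le0.85,\ R\ge2R_*\}$. On $\mathcal W$, let $F$ be the value of the homotopy at time $-1+\zeta\cdot(\kappa+1)$. Elsewhere put $F=F_0$. Then $F$ is equivariant, locally Lipschitz and homotopic to $F_*$.

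\begin{lemma}\label{lem:decay}
Almost everywhere on $\{\lambda(\Theta)<0.8,\ R>3R_*\}$ we have $|F^*\hat e|\le CR^{-3}$.
\end{lemma}

\begin{proof}
On this set $F$ factors through a lift $\hat F$ to $\mathcal D$ of the map $\gamma(\xi)=\gamma_{\kappa(\xi)}(\xi)$. By \eqref{eq:nudot} and \eqref{eq:chain}, $|d\gamma_t|\le C(2L)^\kappa$ for all $t\le\kappa$. The variation of a parallel transport is bounded by that of its initial value, plus the integral of the curvature over the variation of the path. Since also $|d\kappa|\le C2^\kappa$, we obtain
\[
|d\hat F|\le C\kappa(2L)^\kappa\le C(4L)^\kappa .
\]

By Proposition \ref{prop:contract}(b), the third exterior power of $d\rho_\nu^k$ has norm at most $(L\eps_0)^{3k}$. So the third singular value of $d\rho_\nu^k$ is at most $(L\eps_0)^k$. Equivalently, $d\rho_\nu^k$ has norm at most $(L\eps_0)^k$ on a subspace of $T_xX$ of codimension two.

Impose three conditions on $\dot\xi$: that $\dot x$ lie in this subspace, that $d\kappa(\dot\xi)=0$, and that $d\hat F(\dot\xi)$ be horizontal. Together they define a subspace of codimension at most $2+1+2=5$. On unit vectors of this subspace, \eqref{eq:nudot} and \eqref{eq:chain} give
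\[
|d\hat F(\dot\xi)|\le C\bigl((L\eps_0)^k+L^k2^{-k^2}\bigr)\le C(L\eps_0)^\kappa .
\]
Hence the sixth singular value of $d\hat F$ is at most $C(L\eps_0)^\kappa$. Since $n\ge6$, inequality \eqref{eq:eps0} yields
\[
|F^*\hat e|\le C(4L)^{(n-1)\kappa}(L\eps_0)^\kappa\le C8^{-\kappa}\le CR^{-3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We verify \eqref{eq:goal} on three regions.

Where $\lambda(\Theta)\ge0.8$ we have $\lambda(F)>\frac34$, so $F^*\hat e=0$.

Where $R\le3R_*$, the derivative of $F$ is bounded. This region has bounded volume by the first assertion of Lemma \ref{lem:volume}.

The remaining region lies in $\mathcal W$. By Lemmas \ref{lem:volume} and \ref{lem:decay}, the part of it on which $2^i\le R<2^{i+1}$ contributes at most $C\,4^i8^{-i}$. These contributions are summable.

Thus $c_F$ is a bounded cocycle representing the Euler class up to sign. Evaluating it on fundamental cycles gives $|\chi(M)|\le C\norm M$.
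\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} V. Bangert and V. Schroeder, \emph{Existence of flat tori in analytic manifolds of nonpositive curvature}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Bu} M. Bucher-Karlsson, \emph{Simplicial volume of locally symmetric spaces covered by $\mathrm{SL}_3\R/\mathrm{SO}(3)$}, Geom. Dedicata 125 (2007).

\bibitem{BFR} M. Bucher, S. Francaviglia and G. Rago, \emph{Angle cocycles, Euler characteristic, and simplicial volume of smooth manifolds}, arXiv:2610.32342.

\bibitem{CRW} C. Connell, Y. Ruan and S. Wang, \emph{Simplicial volume and isolated, closed totally geodesic submanifolds of codimension one}, arXiv:2410.19981.

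\bibitem{CWremarks} C. Connell and S. Wang, \emph{Some remarks on the simplicial volume of nonpositively curved manifolds}, arXiv:1801.08597.

\bibitem{CWnorms} C. Connell and S. Wang, \emph{Homological norms on nonpositively curved manifolds}, arXiv:1810.00124.

\bibitem{Fr} F. Franceschini, \emph{A characterization of relatively hyperbolic groups via bounded cohomology}, Groups Geom. Dyn. 12 (2018).

\bibitem{G82} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem{G93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem{KW} I. Kim and X. Wan, \emph{Positivity of simplicial volume for closed nonpositively curved four-manifolds with nonzero Euler characteristic}, arXiv:2506.09524.

\bibitem{KL} B. Kleiner and U. Lang, \emph{Higher rank hyperbolicity}, Invent. Math. 221 (2020).

\bibitem{LS} J.-F. Lafont and B. Schmidt, \emph{Simplicial volume of closed locally symmetric spaces of non-compact type}, Acta Math. 197 (2006).

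\bibitem{LyS} A. Lytchak and V. Schroeder, \emph{Affine functions on CAT($\kappa$)-spaces}, Math. Z. 255 (2007).

\bibitem{Mi} I. Mineyev, \emph{Straightening and bounded cohomology of hyperbolic groups}, Geom. Funct. Anal. 11 (2001).

\bibitem{St} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

\bibitem{Ta} A. Tamburelli, \emph{Positivity of simplicial volume of convex projective manifolds}, arXiv:2611.20237.

\end{thebibliography}

\end{document}
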